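\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{tikz}
\usepackage[capitalize, noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\SL}[1]{\mathrm{SL}_2(#1)}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\tr}{\operatorname{tr}}

\title[Maximal subgroups from Teichm\"uller curves]{Maximal subgroups of Hilbert modular groups from Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finitely generated maximal subgroups of infinite index in irreducible lattices of $\SL\R\times\SL\R$, including infinitely many Hilbert modular groups $\SL{\OO_K}$.
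They are commensurable with Veech groups with quadratic trace field.
We describe the subgroups of $\SL{\OO_K}$ that contain such a Veech group.
We also exhibit Teichm\"uller curves in genus four whose Veech group surjects onto $\SL{\OO_K/n\OO_K}$ for every $n$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Maximal subgroups}
A proper subgroup of a group $\Lambda$ is \emph{maximal} when no subgroup lies strictly between it and $\Lambda$.
Margulis and Soifer \cite{MS81} proved that a finitely generated linear group that is not virtually solvable has uncountably many maximal subgroups of infinite index.
These subgroups are produced by Zorn's lemma, and little is known about their structure, see \cite{GM16} and the survey \cite{GGS22}.
A basic problem left by this construction is to decide whether, in an irreducible lattice of higher rank, one of them can be \emph{finitely generated}.
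The question is best known for $\mathrm{SL}_n(\Z)$.

Some neighbouring cases are classical.
A lattice of $\SL\R$ has no such subgroup, because its finitely generated subgroups are intersections of subgroups of finite index \cite{Sc78}.
A product of two free groups has some, namely fibre products over a finitely presented infinite simple group.
If $p$-adic factors are allowed, then $\SL\Z\subset\SL{\Z[1/p]}$ is an example.
To our knowledge, no example was known in an irreducible lattice of a real semisimple Lie group.
We give such examples.

Throughout, $K\subset\R$ is a real quadratic field and $\OO$ is its ring of integers.
The \emph{Hilbert modular group} $\SL\OO$ is an irreducible lattice in $\SL\R\times\SL\R$.

\begin{theorem}\label{thHilbert}
Suppose that the discriminant $D$ of $K$ satisfies $D\equiv 5\mod 8$ and $D\geqslant 53$.
Then $\SL\OO$ has a maximal subgroup of infinite index that is finitely generated and virtually free.
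So does each of its subgroups of finite index.
\end{theorem}

Up to finite index, no assumption on the field is needed.

\begin{theorem}\label{thAll}
For every real quadratic field, there is a subgroup $\Lambda_0\subset\SL\OO$ of finite index with the following property.
Every subgroup $\Lambda\subset\Lambda_0$ of finite index has a maximal subgroup of infinite index that is finitely generated and virtually free.
If $\Lambda$ is torsion-free, this maximal subgroup is free of finite rank.
\end{theorem}

The case of $\mathrm{SL}_n(\Z)$ is not settled here.

\subsection{The flat viewpoint}
Our subgroups come from Teichm\"uller curves.
Such a curve is generated by a translation surface $(X,\omega)$ whose Veech group $\mathrm{SL}(X,\omega)$ is a lattice in $\SL\R$.
When the trace field of this group is $K$, we can \emph{normalise} the surface so that its periods lie in $K^2$, see \cref{reminders}.
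A subgroup of finite index of the Veech group then lies in $\SL\OO$, where it has infinite index.
We show that it has almost no room to grow.

\begin{theorem}\label{thDichotomy}
Let $(X,\omega)$ be a normalised Veech surface with trace field $K$, and let $\Gamma=\mathrm{SL}(X,\omega)\cap\SL\OO$.
There is a group $\Gamma^+\subset\SL\OO$, containing $\Gamma$ with finite index, such that every subgroup of $\SL\OO$ that contains a subgroup of finite index of $\Gamma$ either lies in $\Gamma^+$ or has finite index in $\SL\OO$.
\end{theorem}

For the regular pentagon, the statement becomes elementary. Let $\varphi=\frac{1+\sqrt5}{2}$.

\begin{corollary}\label{corHecke}
Let $G_5$ be the Hecke group generated by
$\left(\begin{smallmatrix}1&\varphi\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
For every $g\in\SL{\Z[\varphi]}$ that is not in $G_5$, the group $\langle G_5,g\rangle$ has finite index in $\SL{\Z[\varphi]}$.
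\end{corollary}

The main input is a theorem of McMullen \cite{MCM03b, MCM22}: every point of $\PP(K)$ is a cusp of $\Gamma$.
We combine it with a theorem of Vaserstein \cite{Va72} on groups generated by elementary matrices.
Forcing finite index by means of unipotent elements is a standard method, see for example \cite{Ve87}.
The closest earlier work that we know of is that of Wei\ss{} \cite{W14}, who studied the maximality of genus two Veech groups among the \emph{Fuchsian} subgroups of $\SL\OO$.
In \cref{thDichotomy} no discreteness in $\SL\R$ is assumed.

\subsection{Monodromy modulo $n$}
To pass from \cref{thDichotomy} to a maximal subgroup, one has to know which subgroups of finite index contain $\Gamma$.
This is a question on the action of the affine group on homology modulo $n$.

We approach it with the method that Le Fils \cite{LF24} used to classify the double covers of Teichm\"uller curves in genus two.
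Commutation with real multiplication bounds the monodromy from above, and explicit Dehn twists in horizontal, vertical and diagonal cylinders bound it from below.
He finds that the monodromy modulo two of a Weierstrass curve is dihedral of order at most twelve, recovering a result of Guti\'errez-Romo and Pardo \cite{GP23}.
The Veech group of such a curve is thus too small modulo two to give \cref{thHilbert}.
We show that this obstruction can disappear in genus four, together with all the other congruence obstructions.

\begin{theorem}\label{thDense}
Suppose that $D\equiv5\mod8$ and $D\geqslant53$.
There is a Veech surface $X_D$ of genus four with trace field $K$, whose Veech group lies in $\SL\OO$ and surjects onto $\SL{\OO/n\OO}$ for every $n\geqslant1$.
\end{theorem}

The surfaces $X_D$ belong to the family of Prym forms discovered by McMullen \cite{MCM06}.
The diagonal cylinders that we use are those of the butterfly moves of \cite{MCM05, LN20}.
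In genus two, monodromy groups modulo odd primes were computed by Freedman and Lucas \cite{FL23}.

\subsection{Organisation of the article}
\cref{reminders} collects the results that we quote.
We prove \cref{thDichotomy} and \cref{corHecke} in \cref{overgroups}.
In \cref{closures} we study congruence closures one prime at a time, and deduce \cref{thAll}.
\cref{twists} introduces the surfaces $X_D$ and four elements of their Veech groups.
These are used in \cref{monodromy} to prove \cref{thDense} and \cref{thHilbert}.
We conclude in \cref{remarks} with some remarks on larger groups.

\section{Veech surfaces and Hilbert modular groups}\label{reminders}
This section fixes notation and states the theorems that will be used without proof.

\subsection{Affine and Veech groups}
Let $(X,\omega)$ be a closed translation surface.
Its Veech group $\mathrm{SL}(X,\omega)\subset\SL\R$ consists of the derivatives of its orientation-preserving affine homeomorphisms.
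It preserves the image of the period map $\Per\colon H_1(X,\Z)\to\mathbb C=\R^2$.
We call $(X,\omega)$ a \emph{Veech surface} when this group is a lattice.

\subsection{Cylinders and cusps}\label{cylinders}
Suppose that a direction decomposes $X$ into maximal cylinders $C_1,\ldots,C_m$ with commensurable moduli.
Let $k_1,\ldots,k_m$ be positive integers proportional to these moduli, with no common divisor.
There is an affine homeomorphism that fixes the boundaries of the cylinders pointwise and twists $C_j$ exactly $k_j$ times.
We call it the \emph{multitwist} in this direction. Its derivative is unipotent.

A \emph{cusp} of a lattice of $\SL\R$ is a point of $\PP(\R)$ fixed by one of its non-trivial unipotent elements.
There are finitely many orbits of cusps.
On a Veech surface, every cusp is the direction of a decomposition as above \cite{V89}.

\subsection{Real multiplication}
The \emph{trace field} of a Veech surface is generated by the traces of its Veech group.
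Suppose that it is $K$.
The periods then span a vector space of dimension two over $K$, see \cite[Theorem 28]{KS00} and \cite{MCM03a}.
After applying an element of $\mathrm{GL}_2^+(\R)$, we may assume that they lie in $K^2$, and we say that the surface is \emph{normalised}.
The Veech group of a normalised surface lies in $\SL K$.
This is the commutation of the affine group with real multiplication \cite[Proposition 1.6]{LF24}, read on periods.
The Veech group preserves the $\OO$-module generated by the periods, so a subgroup of finite index lies in $\SL\OO$.

Every real quadratic field is the trace field of a Veech surface of genus two \cite{MCM03a}.

\begin{theorem}[McMullen {\cite[Theorem A.1]{MCM03b}}, \cite{MCM22}]\label{thCusps}
The set of cusps of the Veech group of a normalised Veech surface with real quadratic trace field $K$ is $\PP(K)$.
\end{theorem}

\begin{definition}
A \emph{full lattice} is a subgroup of $\SL\OO$ that is a lattice in $\SL\R$, for the given inclusion $K\subset\R$, and whose set of cusps is $\PP(K)$.
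\end{definition}

By \cref{thCusps}, the group $\Gamma$ of \cref{thDichotomy} is a full lattice.
A full lattice is not cocompact, hence it is finitely generated and virtually free.
It has infinite index in $\SL\OO$, since the latter contains $\Z^2$.

\subsection{Prym forms}
We will recognise Veech surfaces with the following criterion.

\begin{theorem}[McMullen {\cite[Section 3]{MCM06}}]\label{thPrym}
Let $(X,\omega)$ be a translation surface of genus four with a single zero.
Suppose that it has an affine involution $\iota$ with derivative $-I$ and quotient of genus two.
If an affine homeomorphism with hyperbolic derivative commutes with $\iota$, then $(X,\omega)$ is a Veech surface.
\end{theorem}

\subsection{Subgroups of finite index}
Let us write
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad l(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]

\begin{theorem}[Vaserstein \cite{Va72}, see also \cite{Li81}]\label{thVaserstein}
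For every $m\geqslant1$, the groups $u(m\OO)$ and $l(m\OO)$ generate a subgroup of finite index of $\SL\OO$.
\end{theorem}

\begin{theorem}[Serre \cite{Se70}]\label{thSerre}
Every subgroup of finite index of $\SL\OO$ contains the kernel of the reduction modulo some integer $n\geqslant1$.
\end{theorem}

We also need the corresponding generation result over finite fields.

\begin{theorem}[Dickson, see {\cite[Theorem 2.8.4]{Go80}}]\label{thDickson}
Let $p$ be odd and let $\mu\in\F_{p^2}\setminus\F_p$.
The group generated by $u(1)$ and $l(\mu)$ is $\SL{\F_{p^2}}$, unless $p=3$ and its image in $\mathrm{PSL}_2(\F_9)$ is isomorphic to the alternating group $\mathfrak A_5$.
\end{theorem}

\subsection{Pairs of unipotent elements}\label{pairs}
For a vector $s$ and a scalar $t$, we denote by $T(s,t)$ the linear map
\[
w\mapsto w+t\det(s,w)\,s.
\]
Every unipotent element of $\SL K$ has this form.
The same holds over the $p$-adic completions of $\OO$, where $s$ can be taken \emph{unimodular}: its coordinates generate the unit ideal.
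For $P=T(s,t)$ and $P'=T(s',t')$, we set
\[
\mu(P,P')=\tr(PP')-2=-tt'\det(s,s')^2.
\]
If $\mu=\mu(P,P')$ is a unit, then $\big(t\det(s,s')\,s,\ s'\big)$ is a basis, in which $P$ and $P'$ become $u(1)$ and $l(\mu)$.

\section{Overgroups of a full lattice}\label{overgroups}
We fix a full lattice $\Gamma$ and determine the groups that lie between $\Gamma$ and $\SL\OO$.

\subsection{The rational line at a cusp}
Let $x\in\PP(K)$.
The nilpotent matrices of $M_2(K)$ that vanish on $x$ form a line over $K$, hence a plane over $\Q$.
The unipotent elements of $\Gamma$ fixing $x$ form an infinite cyclic group, generated by some $I+N_x$.
Thus $\Gamma$ singles out a rational line $\ell_x=\Q N_x$ in this plane.
Let $\pm n_x$ be the two generators of $\ell_x\cap M_2(\OO)$, and define
\[
E=\{\pm n_x\mid x\in\PP(K)\},\qquad \Gamma^+=\{g\in\SL\OO\mid gEg^{-1}=E\}.
\]
Conjugation by $g\in\SL\OO$ preserves $M_2(\OO)$, and $g$ permutes $\PP(K)$.
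Therefore $g$ belongs to $\Gamma^+$ if and only if $g\ell_xg^{-1}=\ell_{gx}$ for every $x$.
In particular $\Gamma\subset\Gamma^+$.

\begin{lemma}\label{lemDiscrete}
The group $\Gamma^+$ is a full lattice, and $\Gamma$ has finite index in it.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, the matrix $I+\gamma N_x\gamma^{-1}$ lies in $\Gamma$.
Hence the orbit of $N_x$ under conjugation by $\Gamma$ is closed and discrete in $M_2(\R)$, and so is the orbit of its multiple $n_x$.
Since $\Gamma$ has finitely many orbits of cusps, $E$ is a finite union of such orbits.
It is therefore closed and discrete.

An element of $\Gamma^+$ that is close enough to $I$ in $\SL\R$ must then commute with $n_0$ and $n_\infty$, and is equal to $I$.
Thus $\Gamma^+$ is discrete in $\SL\R$.
It contains the lattice $\Gamma$, so the index is finite and the two groups have the same cusps.
\end{proof}

\subsection{The dichotomy}
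\cref{thDichotomy} is a special case of the next statement.

\begin{proposition}\label{propDichotomy}
Let $\Delta\subset\SL\OO$ be a group containing a subgroup of finite index of $\Gamma$.
If $\Delta$ is not contained in $\Gamma^+$, then it has finite index in $\SL\OO$.
\end{proposition}

\begin{proof}
Let $g\in\Delta\setminus\Gamma^+$.
There is $x\in\PP(K)$ such that $g\ell_xg^{-1}\neq\ell_y$, where $y=gx$.
For some $k\geqslant1$, the group $\Delta$ contains both
\[
I+kN_y\qquad\text{and}\qquad I+k\,gN_xg^{-1}.
\]
The two nilpotent parts vanish on $y$ and are independent over $\Q$.
Hence the unipotent elements of $\Delta$ fixing $y$ form a group of rank two.

Choose $\gamma\in\Gamma\cap\Delta$ with $\gamma y\neq y$.
Conjugating by $\gamma$ gives a unipotent subgroup of $\Delta$ of rank two fixing $\gamma y$.
Let $h\in\mathrm{GL}_2(K)$ send $y$ and $\gamma y$ to the two coordinate axes.
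Then $h\Delta h^{-1}$ contains $u(A)$ and $l(B)$, for two subgroups $A,B\subset K$ of rank two.
Both contain $m\OO$ for some $m\geqslant1$.
By \cref{thVaserstein}, the group $h\Delta h^{-1}$ contains a subgroup of finite index of $\SL\OO$.
The same is true of $\Delta$, because $h$ commensurates $\SL\OO$.
\end{proof}

\subsection{The Hecke group}
Let us deduce \cref{corHecke}.

\begin{proof}
The group $G_5$ is a full lattice for $K=\Q(\sqrt5)$, by a theorem of Leutbecher \cite{Le67}.
It contains $-I$, and its quotient orbifold has area $3\pi/5$.
A non-compact orientable hyperbolic orbifold has area at least $\pi/3$, which is more than half of $3\pi/5$.
Hence $G_5^+=G_5$, and \cref{propDichotomy} applies to $\langle G_5,g\rangle$.
\end{proof}

\section{Congruence closures}\label{closures}
Our goal here is to control the subgroups of finite index that contain a full lattice.
For a rational prime $p$, let $\OO_p=\OO\otimes\Z_p$, and let $\widehat\OO=\prod_p\OO_p$.
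We say that $\mu\in\OO_p$ is \emph{generating} when $\mu\notin\Z_p+p\OO_p$.

\subsection{Separating the primes}
Given $\Gamma\subset\SL\OO$, we denote by $\Gamma_p$ the closed subgroup of $\SL{\OO_p}$ generated by the unipotent elements of $\Gamma$.

\begin{lemma}\label{lemSeparate}
The closure of $\Gamma$ in $\SL{\widehat\OO}$ contains $\prod_p\Gamma_p$.
\end{lemma}

\begin{proof}
If $I+N\in\Gamma$ is unipotent, the closure of its powers is $\{I+xN\mid x\in\widehat\Z\}$.
This group contains the element that is $I+N$ at $p$ and $I$ at all other primes.
\end{proof}

\subsection{Local criteria}
In the three lemmas below, $G$ is a closed subgroup of $\SL{\OO_p}$.

\subsubsection{Inert primes}
The prime two is allowed in this case.

\begin{lemma}\label{lemInert}
Suppose that $p$ is inert, that $G$ surjects onto $\SL{\F_{p^2}}$, and that $G$ contains a unipotent element that is non-trivial modulo $p$.
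Then $G=\SL{\OO_p}$.
\end{lemma}

\begin{proof}
Let $U_n$ be the kernel of the reduction modulo $p^n$.
For $n\geqslant1$ we have $U_n/U_{n+1}\simeq\mathfrak{sl}_2(\F_{p^2})$, and it suffices to show that $G\cap U_n$ surjects onto this quotient.

Let $T(s,t)\in G$ with $s$ unimodular and $t$ a unit.
The conjugates in $G$ of its $p^n$-th power give the matrices $t\det(v,\cdot)v$ for all non-zero $v\in\F_{p^2}^2$.
Rescaling $v$ multiplies this matrix by a square, and every element of a finite field is a sum of squares.
The additive group that these matrices generate is thus a subspace over $\F_{p^2}$.
The vectors $(1,0)$, $(0,1)$ and $(1,1)$ give a basis of $\mathfrak{sl}_2(\F_{p^2})$.
\end{proof}

\subsubsection{Split primes}
Here $\SL{\OO_p}=\SL{\Z_p}\times\SL{\Z_p}$.
Recall that $u(\Z_p)$ and $l(\Z_p)$ generate $\SL{\Z_p}$.
By \cref{pairs}, the group $G$ therefore surjects onto a given factor as soon as it contains unipotent elements $P,P'$ such that $\mu(P,P')$ is a unit in that factor.

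Suppose that $G$ is a proper subgroup and surjects onto both factors.
By Goursat's lemma there are a finite simple group $Q$ and continuous surjections $f_1,f_2\colon\SL{\Z_p}\to Q$ such that
\begin{equation}\label{eqGoursat}
f_1(g_1)=f_2(g_2)\quad\text{for all }(g_1,g_2)\in G.
\end{equation}

\begin{lemma}\label{lemSplit}
Suppose that $p\geqslant5$ is split, that $G$ surjects onto both factors, and that $G$ contains unipotent elements $P,P'$ with $\mu(P,P')$ generating.
Then $G=\SL{\OO_p}$.
\end{lemma}

\begin{proof}
Otherwise \eqref{eqGoursat} holds.
The only finite simple quotient of $\SL{\Z_p}$ is $\mathrm{PSL}_2(\F_p)$, whose automorphisms come from $\mathrm{PGL}_2(\F_p)$ and preserve the square of the trace.
Hence $(\tr g_1)^2\equiv(\tr g_2)^2\mod p$ on $G$.
Write $\mu(P,P')=(\mu_1,\mu_2)$.
The elements $P^{\pm1}P'$ give $(2\pm\mu_1)^2\equiv(2\pm\mu_2)^2$.
Subtracting, we get $\mu_1\equiv\mu_2\mod p$, so $\mu(P,P')$ is not generating.
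\end{proof}

\subsubsection{Ramified primes}
For an odd prime $p$ dividing $D$, we have $\OO_p=\Z_p[\sqrt D]$, with maximal ideal $\mathfrak p=(\sqrt D)$.

\begin{lemma}\label{lemRamified}
Suppose that $p$ is odd and ramified, and that $G$ contains unipotent elements $P,P'$ such that $\mu=\mu(P,P')$ is a generating unit.
Then $G=\SL{\OO_p}$.
\end{lemma}

\begin{proof}
After a change of basis, $G$ contains $u(\Z_p)$ and $l(\mu\Z_p)$.
In particular it surjects onto $\SL{\F_p}$.
Write $\mu=\mu_0+\mu_1\sqrt D$ with $\mu_0,\mu_1\in\Z_p^\times$.
The trace $\tau$ of $g=u(1)\,l(-2\mu/\mu_0)$ is $-2\mu_1\sqrt D/\mu_0$, which generates $\mathfrak p$.
From $g^2=\tau g-I$ we obtain
\[
g^4\equiv I-2\tau g\mod\mathfrak p^2.
\]
Let $U_n$ be the kernel of the reduction modulo $\mathfrak p^n$.
The image of $G\cap U_1$ in $U_1/U_2\simeq\mathfrak{sl}_2(\F_p)$ is thus a non-zero submodule for $\SL{\F_p}$.
As $p$ is odd, this module is irreducible, and the image is everything.
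The commutator induces the Lie bracket $U_1/U_2\times U_n/U_{n+1}\to U_{n+1}/U_{n+2}$, whose values span the target since $p$ is odd.
By induction, $G\cap U_n$ surjects onto $U_n/U_{n+1}$ for all $n$.
\end{proof}

\subsection{The closure of a full lattice}
The next statement is an instance of strong approximation \cite{Wei84}.
The lemmas above give a direct proof.

\begin{proposition}\label{propOpen}
The closure of a full lattice $\Gamma$ in $\SL{\widehat\OO}$ is open.
\end{proposition}

\begin{proof}
Let us first find unipotent elements $P,P'\in\Gamma$ with $\mu(P,P')\notin\Q$.
For $x\in K^\times$, the group $\Gamma$ contains non-trivial elements
\[
P_\infty=T((1,0),t_\infty),\qquad P_0=T((0,1),t_0),\qquad P_x=T((x,1),t_x).
\]
They satisfy
\[
\frac{\mu(P_\infty,P_0)\,\mu(P_\infty,P_x)}{\mu(P_0,P_x)}=-\frac{t_\infty^2}{x^2},
\]
which cannot be rational for every $x\in K^\times$.
We fix $P=I+N$ and $P'=I+N'$ with $\mu=\mu(P,P')$ irrational.

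For every $p$, the Lie algebra over $\Q_p$ of the closed subgroup $\Gamma_p$ contains $N$, $N'$ and $H=[N,N']$.
It also contains $[H,N]=2\mu N$ and $[H,N']=-2\mu N'$.
Since $1$ and $\mu$ span $K\otimes\Q_p$, this Lie algebra is $\mathfrak{sl}_2(K\otimes\Q_p)$, and $\Gamma_p$ is open.

All but finitely many primes $p$ are unramified, at least five, and such that $\mu$ is a generating unit of $\OO_p$.
For these we have $\Gamma_p=\SL{\OO_p}$, by \cref{thDickson} and \cref{lemInert} if $p$ is inert, and by \cref{lemSplit} if $p$ is split.
We conclude with \cref{lemSeparate}.
\end{proof}

\subsection{Maximality}
Let $\Gamma$ be a full lattice.
We denote by $\Lambda_0$ the intersection of $\SL\OO$ with the closure of $\Gamma^+$ in $\SL{\widehat\OO}$.
It has finite index in $\SL\OO$ by \cref{propOpen}.

\begin{proposition}\label{propMaximal}
For every subgroup $\Lambda\subset\Lambda_0$ of finite index, $\Gamma^+\cap\Lambda$ is a maximal subgroup of $\Lambda$.
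It has infinite index, and is finitely generated and virtually free.
\end{proposition}

\begin{proof}
The last sentence holds because $\Gamma^+\cap\Lambda$ is a full lattice.
Let $\Delta$ be a group with $\Gamma^+\cap\Lambda\subsetneq\Delta\subset\Lambda$.
It is not contained in $\Gamma^+$, so it has finite index in $\SL\OO$ by \cref{propDichotomy}.
By \cref{thSerre}, it contains the kernel of the reduction modulo some $n$.

Let $h\in\Lambda$.
By definition of $\Lambda_0$, there is $\gamma\in\Gamma^+$ congruent to $h$ modulo $n$, and then $h^{-1}\gamma\in\Delta\subset\Lambda$.
Hence $\gamma\in\Gamma^+\cap\Lambda\subset\Delta$, and $h\in\Delta$.
Thus $\Delta=\Lambda$.
\end{proof}

\cref{thAll} follows.

\begin{proof}
Take a Veech surface of genus two with trace field $K$ and normalise it.
It provides a full lattice, to which we apply \cref{propMaximal}.
A torsion-free lattice of $\SL\R$ with a cusp is free of finite rank.
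\end{proof}

\section{Twists on a family of genus four surfaces}\label{twists}
From now on we assume that $D\equiv5\mod8$ and $D\geqslant53$.
We set
\[
\eta=\frac{1+\sqrt D}{2},\qquad b=\frac{D-1}{4}.
\]
Then $\OO=\Z+\Z\eta$ and $\eta^2=\eta+b$.
Our assumptions say that $b$ is odd and that $\eta>4$.

\subsection{The surfaces $X_D$}
We glue eight rectangles as in \cref{figSurface}.
The rectangles $1,2,4,5$ are unit squares.
The rectangles $3$ and $6$ have width $\eta-2$ and height $1$, while $7$ and $8$ have width $1$ and height $\eta-1$.
The right neighbour and the upper neighbour of a rectangle are given respectively by the permutations
\[
\alpha=(1\ 2\ 3)(4\ 5\ 6),\qquad \beta=(1\ 4\ 7)(2\ 5\ 8).
\]
We denote by $X_D$ the resulting translation surface, and by $\Gamma_D$ its Veech group.

\begin{figure}[h!]
\begin{tikzpicture}[xscale=0.75,yscale=0.45]
\fill[orange!20] (0,0) rectangle (6,1);
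\fill[orange!20] (-4,1) rectangle (2,2);
\fill[orange!20] (1,2) rectangle (2,7);
\fill[orange!20] (0,-5) rectangle (1,0);
\fill[orange!55] (2,0) -- (3,0) -- (6,1) -- (5,1) -- cycle;
\fill[orange!55] (5,0) -- (6,0) -- (6,0.333) -- cycle;
\fill[orange!55] (0,0) -- (3,1) -- (2,1) -- (0,0.333) -- cycle;
\draw (0,0) rectangle (1,1);
\draw (1,0) rectangle (2,1);
\draw (2,0) rectangle (6,1);
\draw (0,1) rectangle (1,2);
\draw (1,1) rectangle (2,2);
\draw (-4,1) rectangle (0,2);
\draw (0,-5) rectangle (1,0);
\draw (1,2) rectangle (2,7);
\node at (0.5,0.5) {$1$};
\node at (1.5,0.5) {$2$};
\node at (4,0.5) {$3$};
\node at (0.5,1.5) {$4$};
\node at (1.5,1.5) {$5$};
\node at (-2,1.5) {$6$};
\node at (0.5,-2.5) {$7$};
\node at (1.5,4.5) {$8$};
\node at (4,-0.7) {$\eta-2$};
\node at (2.8,4.5) {$\eta-1$};
\end{tikzpicture}
\caption{The surface $X_D$, with a diagonal cylinder of holonomy $(\eta,2)$. The two ends of each row and of each column are identified.}
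\label{figSurface}
\end{figure}

\subsubsection{The stratum}
Turning once around the top right corner of a rectangle applies the permutation
\[
\beta^{-1}\alpha^{-1}\beta\alpha=(2\ 8\ 7\ 3\ 6\ 4\ 5).
\]
There are thus two vertices: the centre of the figure, which is a regular point, and a cone point of angle $14\pi$.
Hence $X_D$ has genus four and a single zero.

\subsubsection{The involution}
The permutation $(1\ 5)(2\ 4)(3\ 6)(7\ 8)$ conjugates $\alpha$ and $\beta$ to their inverses.
The half-turn about the centre of the figure therefore defines an affine involution $\iota$ with derivative $-I$.
It preserves no rectangle and no edge, so its fixed points are the two vertices.
By the Riemann--Hurwitz formula, the quotient has genus two.

\subsubsection{The periods}
All the edges have holonomy in $\OO^2$.
The horizontal and vertical core curves have periods $(1,0)$, $(\eta,0)$, $(0,1)$ and $(0,\eta+1)$.
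Hence the group of periods is exactly $\OO^2$, and $\Gamma_D\subset\SL\OO$.

\subsection{Horizontal and vertical twists}
Two horizontal cylinders have circumference $\eta$ and height $1$.
The other two have circumference $1$ and height $\eta-1$.
The shear $u(\eta)$ twists the former once and the latter $\eta(\eta-1)=b$ times.
In the same way, $l(\eta+1)$ twists two vertical cylinders once, and the other two $(\eta+1)(\eta-2)=b-2$ times.

Both multitwists commute with $\iota$.
Their product has trace $2+b+2\eta$, which is irrational and larger than two.
By \cref{thPrym}, the surface $X_D$ is a Veech surface with trace field $K$.
By \cref{thCusps}, the group $\Gamma_D$ is a full lattice.

\subsection{Primitivity of the multitwists}
In every direction, the coprimality of the twisting numbers is reflected in the derivative.

\begin{lemma}\label{lemPrimitive}
Let $I+N$ be the derivative of the multitwist in a direction $x\in\PP(K)$.
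Then $N$ is non-zero modulo $p\OO$ for every prime $p$.
\end{lemma}

\begin{proof}
Let $C_1,\ldots,C_m$ be the cylinders in the direction $x$, with core curves $c_j$ and coprime twisting numbers $k_j$.
Choose $j$ such that $p$ does not divide $k_j$.
Let $y$ be a saddle connection that crosses $C_j$ once and stays in it.
It is a closed curve since there is a single zero, and
\[
N\,\Per(y)=\pm k_j\Per(c_j).
\]
It is thus enough to show that $\Per(c_j)\notin p\OO^2$.

A cylinder preserved by $\iota$ would contain two fixed points in its interior, whereas only one fixed point is regular.
So $\iota_*c_j=\pm c_i$ for some $i\neq j$, and $c_i\cdot y=0$.
This gives
\[
c_j\cdot(y-\iota_*y)=c_j\cdot y-\iota_*c_j\cdot y=\pm1.
\]

The $\iota$-invariant classes form a saturated subgroup of rank four of $H_1(X_D,\Z)$.
They have zero period because $\iota$ has derivative $-I$.
The kernel of $\Per$ has rank $8-4=4$, so it consists exactly of these classes.
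If $\Per(c_j)$ were in $p\OO^2$, we could write $c_j=pz+h$ with $z\in H_1(X_D,\Z)$ and $h$ invariant.
As $h\cdot(y-\iota_*y)=0$, the intersection number above would be a multiple of $p$.
\end{proof}

As a consequence, a single cylinder suffices to compute a multitwist.

\begin{lemma}\label{lemOneCylinder}
Suppose that $X_D$ has a maximal cylinder with unimodular holonomy $s\in\OO^2$ and area $\eta+m$, where $m\in\Z$.
Then $\Gamma_D$ contains $T(s,\eta-1-m)$.
\end{lemma}

\begin{proof}
The derivative of the multitwist in the direction of $s$ has the form $T(s,t)$, and $t\in\OO$ because $s$ is unimodular.
It twists the given cylinder $|t|(\eta+m)$ times, so $t(\eta+m)$ is an integer.
Since
\[
(\eta+m)(\eta-1-m)=b-m-m^2,
\]
the number $t$ is a rational multiple of $\eta-1-m$.
Neither of them is divisible in $\OO$ by an integer larger than one, by \cref{lemPrimitive} in the case of $t$.
Hence $t=\pm(\eta-1-m)$, and the two signs give inverse matrices.
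\end{proof}

\subsection{Diagonal cylinders}
Consider the open horizontal cylinder made of the rectangles $1,2,3$, together with the open top edge of $3$, which is glued to its bottom edge.
This subset of $X_D$ is isometric to the torus $\R^2/(\eta\Z\times\Z)$ minus a closed horizontal slit of length two.
Both ends of the slit correspond to the zero.

A closed geodesic of this torus with holonomy $(\eta,2)$ meets the horizontal circle of the slit in two points, at distance $\eta/2$ from each other.
Since $\eta/2>2$, the geodesics that miss the slit sweep out a cylinder, of area $2(\eta/2-2)=\eta-4$.
Each of its boundary components passes through an end of the slit, so it is a maximal cylinder of $X_D$.

The rectangles $1,4,7$ form in the same way the torus $\R^2/(\Z\times(\eta+1)\Z)$ minus a vertical slit of length two.
They contain a maximal cylinder with holonomy $(2,\eta+1)$ and area $(\eta+1)-4=\eta-3$.

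The norms of $\eta$ and $\eta+1$ are $-b$ and $2-b$, which are odd.
Both holonomy vectors are therefore unimodular, and \cref{lemOneCylinder} applies.
\cref{tabTwists} lists the four elements $P_i=T(s,t)$ of $\Gamma_D$ that we have found.

\begin{table}[!h]
\centering
\begin{tabular}{|c||c|c|c|c|}
\hline
Element & $P_1$ & $P_2$ & $P_3$ & $P_4$\\
\hline
Holonomy $s$ & $(1,0)$ & $(0,1)$ & $(\eta,2)$ & $(2,\eta+1)$\\
\hline
Area & $\eta-1$ & $\eta-2$ & $\eta-4$ & $\eta-3$\\
\hline
Parameter $t$ & $\eta$ & $\eta+1$ & $\eta+3$ & $\eta+2$\\
\hline
\end{tabular}
\medskip
\caption{Four cylinders of $X_D$ and their multitwists.}
\label{tabTwists}
\end{table}

\section{Monodromy of $X_D$ modulo $n$}\label{monodromy}
We now show that the group $\Gamma_p$ attached to $\Gamma=\Gamma_D$ in \cref{closures} is $\SL{\OO_p}$ for every prime $p$.
Writing $\mu_{ij}=\mu(P_i,P_j)$, we read from \cref{tabTwists} that
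\begin{align*}
\mu_{12}&=-\eta(\eta+1)=-(b+2\eta),\\
\mu_{13}&=-4\eta(\eta+3)=-4(b+4\eta),\\
\mu_{24}&=-4(\eta+1)(\eta+2).
\end{align*}
In particular $\mu_{12}$ and $\mu_{13}$ are generating at every odd prime.

\subsection{The prime two}
The prime two is inert because $D\equiv5\mod8$.
The horizontal and vertical twists are not enough here, and we use the abundance of cusps.

\begin{lemma}\label{lemTwo}
We have $\Gamma_2=\SL{\OO_2}$.
\end{lemma}

\begin{proof}
Since $b$ is odd, $\mu_{12}\equiv1\mod2$.
Modulo two, $P_1$ and $P_2$ thus generate a conjugate $S$ of $\SL{\F_2}$ in $\SL{\F_4}\simeq\mathfrak A_5$.
This subgroup has order six, hence is maximal.
Its three involutions fix one point each in $\PP(\F_4)$, which has five points.

Let $s\in\OO^2$ be a unimodular vector that reduces to one of the two remaining points.
Its direction is a cusp.
By \cref{lemPrimitive}, the corresponding multitwist reduces to an involution fixing that point, which is not in $S$.
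Therefore $\Gamma_2$ surjects onto $\SL{\F_4}$, and we conclude with \cref{lemInert}.
\end{proof}

\subsection{The odd primes}
The diagonal twists take over at the primes where $P_1$ or $P_2$ becomes trivial.

\begin{lemma}\label{lemUnit}
Let $\mathfrak p$ be a prime ideal of $\OO$ of odd norm.
If $\eta\notin\mathfrak p$, then $\mu_{12}$ or $\mu_{13}$ is a unit modulo $\mathfrak p$.
If $\eta\in\mathfrak p$, then $\mu_{24}$ is.
\end{lemma}

\begin{proof}
If $\eta\not\equiv0,-1$, then $\mu_{12}$ is a unit.
If $\eta\equiv-1$, then $\mu_{13}\equiv8$.
If $\eta\equiv0$, then $\mu_{24}\equiv-8$.
\end{proof}

\begin{lemma}\label{lemOdd}
We have $\Gamma_p=\SL{\OO_p}$ for every odd prime $p$.
\end{lemma}

\begin{proof}
Suppose first that $p$ is ramified.
Then $2\eta\equiv1$ modulo the prime ideal above $p$.
By \cref{lemUnit}, one of $\mu_{12}$ and $\mu_{13}$ is a generating unit, and \cref{lemRamified} applies.

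Suppose that $p$ is inert.
Then $\mu_{12}$ reduces to an element of $\F_{p^2}\setminus\F_p$.
By \cref{thDickson} and \cref{lemInert}, it only remains to exclude $\mathfrak A_5$ when $p=3$.
In that case $D\equiv2$ and $b\equiv1\mod3$, so that
\[
\tr(P_1P_2)=2-b-2\eta\equiv1+\eta,\qquad (1+\eta)^2\equiv2\mod3.
\]
Hence $(P_1P_2)^2$ has trace zero modulo three, and $P_1P_2$ has order four in $\mathrm{PSL}_2(\F_9)$.
The group $\mathfrak A_5$ has no element of order four.

Suppose finally that $p$ is split.
By \cref{lemUnit}, the group $\Gamma_p$ surjects onto both factors.
If $p\geqslant5$, we apply \cref{lemSplit} to $P_1$ and $P_2$.
If $p=3$ and $\Gamma_3$ were a proper subgroup, then \eqref{eqGoursat} would hold.
The group $\SL{\Z_3}$ is prosolvable and is generated by the conjugates of $u(\Z_3)$.
So $Q$ has order three, and $f_i(u(t))$ is trivial exactly when $3$ divides $t$.
Now $b\equiv0\mod3$, hence $\eta$ reduces to $0$ in one factor and to $1$ in the other.
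The element $P_1=u(\eta)$ contradicts \eqref{eqGoursat}.
\end{proof}

\subsection{Conclusion}
We are ready to prove \cref{thDense} and \cref{thHilbert}.

\begin{proof}
By \cref{lemTwo,lemOdd,lemSeparate}, the group $\Gamma_D$ is dense in $\SL{\widehat\OO}$.
It therefore surjects onto $\SL{\OO/n\OO}$ for every $n$, which is \cref{thDense}.
For the full lattice $\Gamma_D$, the group $\Lambda_0$ of \cref{propMaximal} is then the whole of $\SL\OO$.
Thus $\Gamma_D^+$ is a maximal subgroup of $\SL\OO$, and $\Gamma_D^+\cap\Lambda$ is maximal in $\Lambda$ for every $\Lambda$ of finite index.
These subgroups have infinite index and are finitely generated and virtually free.
\end{proof}

\section{Remarks on larger groups}\label{remarks}
We return to an arbitrary real quadratic field, and record two consequences of \cref{propDichotomy}.

\subsection{Two Teichm\"uller curves}
Two Veech groups with the same quadratic trace field, in normalised position, virtually generate an arithmetic group unless they are commensurable.

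\begin{corollary}
Two full lattices either share a subgroup of finite index, or generate a subgroup of finite index of $\SL\OO$.
\end{corollary}

\begin{proof}
If $\langle\Gamma,\Gamma'\rangle$ has infinite index, then it lies in $\Gamma^+$.
The lattices $\Gamma$ and $\Gamma'$ then both have finite index in $\Gamma^+$.
\end{proof}

\subsection{Allowing denominators}
The dichotomy persists in $\SL K$.

\begin{proposition}
Let $\Gamma$ be a full lattice and let $\Gamma\subset\Delta\subset\SL K$.
Either $\Gamma$ has finite index in $\Delta$, or $\Delta$ contains a subgroup of finite index of $\SL\OO$.
\end{proposition}

\begin{proof}
Suppose that the second alternative fails, so that $\Delta\cap\SL\OO\subset\Gamma^+$.
For $g\in\Delta$, the group $g\Gamma g^{-1}\cap\SL\OO$ has finite index in $g\Gamma g^{-1}$.
It is a lattice contained in $\Gamma^+$, hence $g$ commensurates $\Gamma$.
The cusps of $\Gamma$ have irrational cross-ratios, so $\Gamma$ is not arithmetic.
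By the commensurator theorem of Margulis \cite{Ma91}, a non-arithmetic lattice of $\SL\R$ has finite index in its commensurator.
\end{proof}

\subsection{Limits of the method}
The assumptions on $D$ in \cref{thHilbert} are used only to construct $X_D$ and its twists and to compute their reductions.
We have not determined whether $\SL\OO$ itself has a finitely generated maximal subgroup of infinite index for the remaining discriminants.
The assumption that $K$ is quadratic plays a deeper role, through \cref{thCusps}.
We do not know a substitute for that theorem in Hilbert modular groups of higher degree, or in $\mathrm{SL}_n(\Z)$.

\end{document}
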